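\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\dz}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\topic}[1]{\medskip\noindent{\bf #1}\ }

\title{Global linearization without KAM\\ in any number of frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth diffeomorphism of $\T^d$, $d\geq 2$, with a Diophantine rotation vector is smoothly conjugated to a translation if and only if its iterates are uniformly quasiconformal. In particular, bi-Lipschitz conjugacies to Diophantine translations are smooth. We also prove that continuous reducibility of a multi-frequency cocycle to a Diophantine unitary matrix implies smooth reducibility, and we apply this to Schr\"odinger operators. No smallness is assumed.
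\end{abstract}

\subsection*{Introduction}

This paper is about two linearization problems in quasi-periodic dynamics with $d\geq2$ frequencies. One is to conjugate a diffeomorphism of $\T^d=\R^d/\Z^d$ to a translation $T_\al:x\mapsto x+\al$. The other is to conjugate a cocycle
\begin{eqnarray*}
(\al,A)&:&\T^d\times\C^m\to\T^d\times\C^m\\
&&(x,w)\mapsto(x+\al,A(x)w)
\end{eqnarray*}
to a constant one.

Close to translations, or to constants, both problems are solved by KAM theory under Diophantine conditions \cite{Ar,Mo,El}. With one frequency there is also a global theory, due to Herman and Yoccoz for circle diffeomorphisms \cite{He,Yo}, and to Avila and Krikorian for cocycles \cite{AK}. It relies on continued fractions, on the Denjoy--Koksma inequality and on renormalization. These tools are lost when $d\geq 2$. Our purpose is to prove global results that do not use them.

We write $\dz{\cdot}$ for the distance to $\Z$. A vector $\al\in\R^d$ is \emph{Diophantine} if there are $\gamma,\tau>0$ such that $\dz{l\cdot\al}\geq\gamma|l|^{-\tau}$ for all $l\in\Z^d\setminus\{0\}$. Let $f$ be a diffeomorphism of $\T^d$ homotopic to the identity, with a lift $F$. We say that $f$ has \emph{rotation vector} $\al$ if $F^n(x)/n\to\al$ for at least one $x$. We say that $f$ is \emph{uniformly quasiconformal} if
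\[
\sup_{n\geq0}\ \sup_{x\in\T^d}\ \|Df^n(x)\|\,\|Df^n(x)^{-1}\|<\infty .
\]
Our main result is the following.

\begin{theorem}\label{t1}
Let $d\geq2$, and let $f$ be a $C^\infty$ diffeomorphism of $\T^d$, homotopic to the identity, with a Diophantine rotation vector $\al$. Then $f$ is $C^\infty$-conjugated to $T_\al$ if and only if it is uniformly quasiconformal. In this case, if $f$ is real analytic, so is the conjugacy.
\end{theorem}

\begin{corollary}\label{c1}
Let $\al$ be Diophantine and let $h$ be a homeomorphism of $\T^d$, $d\geq2$, such that $h\circ T_\al\circ h^{-1}$ is a $C^\infty$ diffeomorphism. If $h$ is bi-Lipschitz, or only quasiconformal, then $h$ is a $C^\infty$ diffeomorphism.
\end{corollary}

\topic{The Herman--Yoccoz theorem.}
Every circle diffeomorphism is uniformly quasiconformal. So for $d=1$ the statement of Theorem \ref{t1} is exactly the theorem of \cite{He,Yo}, and Theorem \ref{t1} extends it to all dimensions. Our proof requires $d\geq2$ and does not reprove the case of the circle.

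\topic{Earlier results on $\T^d$.}
It is a classical question whether a topological conjugacy between a smooth diffeomorphism of $\T^d$ and a Diophantine translation must be smooth (see the survey \cite{FK2}). The positive results that we know of are perturbative. They assume that $f$ is close to the translation in a high norm \cite{Ar,Mo,Ka}, or that the conjugacy already has a number of derivatives that grows with $\tau$. We are not aware of an earlier proof of Corollary \ref{c1}, even for $h$ a $C^1$ diffeomorphism. Uniform quasiconformality was used as a substitute for Denjoy's theory on $\T^2$ by Norton and Sullivan \cite{NS}, in their study of wandering domains.

\topic{Commuting diffeomorphisms.}
The $C^\infty$ part of Theorem \ref{t1} also holds for commuting diffeomorphisms with simultaneously Diophantine rotation vectors, see Remark \ref{r1}. On the circle this is a theorem of Fayad and Khanin \cite{FKh}.

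\topic{The case of cocycles.}
For linear cocycles a continuous conjugacy is enough, whatever the size of the matrices.

\begin{theorem}\label{t2}
Let $d,m\geq1$, $\al\in\R^d$, $A\in C^\infty(\T^d,GL(m,\C))$ and $\Lambda=\mathrm{diag}(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_m})$ with $\theta_j\in\R$. Suppose that there exists $B\in C^0(\T^d,GL(m,\C))$ with
\[
B(x+\al)A(x)B(x)^{-1}=\Lambda .
\]
\begin{itemize}
\item[(a)] There exist $B_N\in C^\infty(\T^d,GL(m,\C))$, $N\geq 1$, such that, for all $s$ and $\eps>0$,
\[
\|B_N^{\pm1}\|_s\leq C(s,\eps)N^{\eps},\qquad \|B_N(\cdot+\al)AB_N^{-1}-\Lambda\|_s\leq C(s,\eps)N^{\eps-1}.
\]
\item[(b)] Suppose that $\al$ is Diophantine and that, for some $\gamma,\tau>0$, each of the numbers $\dz{l\cdot\al+\theta_i-\theta_j}$, $l\in\Z^d$, is either $0$ or at least $\gamma(1+|l|)^{-\tau}$. Then $B$ is $C^\infty$.
\end{itemize}
\end{theorem}

With one frequency and values in $SL(2,\R)$, more is known. An $L^2$ conjugacy to rotations can be improved to a smooth one for almost every fibered rotation number. This was proved in \cite{AK,FK1} under Diophantine conditions on $\al$. For all irrational $\al$ it was proved in the analytic case in \cite{AFK}, in ultradifferentiable classes in \cite{CGYZ}, and in the smooth case by Argentieri and Fayad \cite{AF}. All these results go through renormalization. With several frequencies, the reducibility and rigidity theorems of \cite{El,HP,HWZ} concern cocycles close to constants.

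\topic{Applications to multi-frequency Schr\"odinger operators.}
Let $A\in C^\infty(\T^d,SL(2,\R))$ be homotopic to a constant. Parametrize the unit vectors of $\R^2$ by $y\mapsto(\cos2\pi y,\sin2\pi y)$, and lift the action of $(\al,A)$ on them to a homeomorphism $S$ of $\T^d\times\R$. Write $S^n(x,y)=(x+n\al,y_n)$. If $T_\al$ is minimal, the fibered rotation number $\rho=\lim y_n/n$ exists and does not depend on $(x,y)$. We denote by $R_\rho$ the rotation of angle $2\pi\rho$.

\begin{theorem}\label{t3}
Suppose that $(\al,\rho)\in\R^{d+1}$ is Diophantine. There exists $B\in C^\infty(\T^d,SL(2,\R))$ with $B(x+\al)A(x)B(x)^{-1}=R_\rho$ if and only if $\sup_{n\geq0}|y_n-n\rho|<\infty$ for one orbit of $S$.
\end{theorem}

Consider now, for $v\in C^\infty(\T^d,\R)$,
\[
(H_xu)_n=u_{n+1}+u_{n-1}+v(x+n\al)u_n,\qquad
A_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
\]
Let $\nu_n(E,x)$ be the number of eigenvalues below $E$ of the restriction of $H_x$ to $\{0,\dots,n-1\}$, and let $\mathsf N(E)=\lim\nu_n(E,x)/n$ be the integrated density of states. With the usual lift, Sturm's oscillation theorem gives $\nu_n=n-2(y_n-y)+O(1)$ and $\mathsf N=1-2\rho$. Theorem \ref{t3} therefore characterizes reducible energies, at any coupling, by the remainder in the counting function.

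\begin{corollary}\label{c2}
Suppose that $(\al,\mathsf N(E))$ is Diophantine. Then $(\al,A_{v,E})$ is smoothly conjugated to a constant rotation if and only if $\nu_n(E,x)-n\mathsf N(E)$ is bounded in $n$ for one $x$.
\end{corollary}

A second application concerns the Aubry dual operator on $\Z^d$.

\begin{corollary}\label{c3}
Let $(\al,\theta)\in\R^{d+1}$ be Diophantine and let $E\in\R$. Every $w\in\ell^1(\Z^d)$ that solves
\[
\sum_{l\in\Z^d}\hat v(l)w_{n-l}+2\cos\big(2\pi(\theta+n\cdot\al)\big)w_n=Ew_n
\]
decays faster than any power of $|n|$.
\end{corollary}

\topic{What is not proved.}
We do not settle the question of \cite{FK2} for conjugacies that are merely continuous, except for the skew products of Theorem \ref{t3}. Nor do we prove, for $d\geq2$, that almost every energy is either reducible or has a positive Lyapunov exponent. Kotani theory gives an $L^2$ conjugacy to variable rotations, which is weaker than the hypothesis of Theorem \ref{t2}.

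\topic{Main novelties and outline of the proof.}
Two ideas are borrowed. The first is to estimate the derivatives of an iterate by combining the chain rule with Hadamard's inequalities. The second is to obtain smooth convergence by interpolating a decay of low norms against a slower growth of high norms. Both appear in \cite{He,Yo}, and for cocycles in Proposition 3 and in the convergence proof of \cite{AF}.

The new point is that all the derivatives of the iterates grow more slowly than any power of $n$, with no arithmetic condition and no initial smallness. For cocycles the argument goes as follows. Fix $s$, and look at the iterates up to time $n$ on balls of radius $t$ so small that their rescaled $s$-th derivatives are at most $1$. By equicontinuity they are almost constant on these balls, so their rescaled derivatives of orders $1,\dots,s-1$ are almost zero. A product of $K$ of them then has an $s$-th derivative of size $K$, instead of the expected $K^s$. Multiplying the time by $K$ thus costs only a factor $K^{-2/s}$ in the radius, and $s$ is arbitrary.

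For diffeomorphisms, ``almost constant'' is replaced by ``almost linear'', which comes from Liouville's theorem on conformal maps. Since $Df^n$ is not known to be bounded, the radii have to be measured in a gauge that is invariant under $f$.

The Diophantine condition is used only at the end, to get a polynomial rate of approximation in the $C^0$ norm. There is no KAM scheme in the $C^\infty$ results. The local theorem of Arnold and Moser is used only to pass from $C^\infty$ to analytic.

\topic{Plan of the paper.}
Section \ref{s2} states the three main propositions and derives Theorems \ref{t1} and \ref{t2} from them. The estimate on iterated cocycles is proved in Section \ref{s3}. In Section \ref{s4} we describe the closure of the iterates of $f$, and in Section \ref{s5} we estimate their derivatives. Theorem \ref{t3} and Corollary \ref{c3} are proved in Section \ref{s6}. Two standard lemmas are left to the Appendix.

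\section{Notations and definitions}\label{s1}

Matrices carry the operator norm, and $\BB(r)$ is the closed ball of radius $r$ around $0\in\R^d$. For a function $\phi$ we put $|\phi|_0=\sup|\phi|$ and $\|\phi\|_s=\sum_{j\leq s}|D^j\phi|_0$. The iterates of a cocycle are $A^{(n)}(x)=A(x+(n-1)\al)\cdots A(x)$. The letter $C$ denotes constants that may change from line to line. On $\T^d$ and on $\BB(1)$ we have Hadamard's inequality: for $0<j<s$,
\begin{equation}\label{had}
|D^j\phi|_0\leq C(s)\Big(|\phi|_0^{1-j/s}\,|D^s\phi|_0^{j/s}+|\phi|_0\Big).
\end{equation}

For an invertible matrix $M$, let $\mathcal H(M)=\|M\|\,\|M^{-1}\|$. We will use three known results. The first two are classical and require $d\geq2$ (see \cite[Chapter 11]{Hei} and \cite{GMP}).

\medskip\noindent{\bf (Q1)} \emph{Quasisymmetry.} For every $H\geq 1$ there are $C_0\geq1$ and $a\in(0,1]$ with the following property. If $g$ is a diffeomorphism of $\R^d$ with $\mathcal H(Dg)\leq H$ everywhere, then for distinct $x,y,z$ and $r=|x-y|/|x-z|$,
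\begin{equation}\label{qs}
C_0^{-1}\min(r^a,r^{1/a})\leq\frac{|g(x)-g(y)|}{|g(x)-g(z)|}\leq C_0\max(r^a,r^{1/a}).
\end{equation}
In particular, any sequence of such maps with $g(0)=0$ and $|g(e_1)|=1$ has a subsequence that converges locally uniformly to a homeomorphism of $\R^d$.

\medskip\noindent{\bf (Q2)} \emph{Liouville's theorem.} Suppose that diffeomorphisms $g_i$ of $\R^d$ converge locally uniformly to a homeomorphism $g$ of $\R^d$, and that $\mathcal H(Dg_i)\to1$ locally uniformly. Then $g$ is $1$-quasiconformal, hence a similarity.

\medskip\noindent{\bf (Q3)} \emph{Bounded cocycles} (Coronel, Navas and Ponce \cite{CNP}). Consider a continuous $GL(d,\R)$ cocycle over a minimal group action on a compact metric space. If all its values and their inverses are uniformly bounded, then it is continuously conjugated to an $O(d)$ cocycle.

\section{Main estimates and proof of Theorems \ref{t1} and \ref{t2}}\label{s2}

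In Propositions \ref{p1} and \ref{p2}, $f$ is a uniformly quasiconformal $C^\infty$ diffeomorphism of $\T^d$, $d\geq2$, homotopic to the identity. We only assume that its rotation vector $\al$ is such that $T_\al$ is minimal.

\begin{proposition}\label{p1}
There is a homeomorphism $k$ of $\R^d$, with $k-\id$ periodic, such that the maps $\Phi_\theta(x):=k^{-1}(k(x)+\theta)$, $\theta\in\R^d$, satisfy
\begin{equation}\label{avg}
F=\Phi_\al,\qquad k(x)=\int_{[0,1]^d}(\Phi_\theta(x)-\theta)\,d\theta,
\end{equation}
\begin{equation}\label{hol}
|\Phi_\theta-\id|_0\leq C|\theta|^{1/2}\quad\text{for }|\theta|\leq1 .
\end{equation}
\end{proposition}

\begin{proposition}\label{p2}
For all $j\geq1$ and $\eps>0$, we have $|D^jF^n|_0\leq C(j,\eps)n^\eps$ for $n\geq1$.
\end{proposition}

\begin{proposition}\label{p3}
Let $\al\in\R^d$ and $A\in C^\infty(\T^d,GL(m,\C))$. If the family $(A^{(n)})_{n\geq0}$ is uniformly bounded and equicontinuous, then for all $j$ and $\eps>0$ we have $\|A^{(n)}\|_j\leq C(j,\eps)n^\eps$ for $n\geq1$.
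\end{proposition}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
If $f$ is smoothly conjugated to $T_\al$, the derivatives $Df^{\pm n}$ are bounded, so $f$ is uniformly quasiconformal.

Conversely, let $\theta\in[0,1]^d$. By Lemma \ref{ldense} of the Appendix there is $c>0$ and, for every $i\geq0$, there are $0\leq n_i\leq2^i$ and $p_i\in\Z^d$ with $|n_i\al+p_i-\theta|\leq C2^{-ci}$. Let $g_i:=F^{n_i}+p_i=\Phi_{n_i\al+p_i}$. By \eqref{hol} and Proposition \ref{p2}, for every $s\geq 1$,
\[
|g_i-\Phi_\theta|_0\leq C2^{-ci/2},\qquad |D^{2s}g_i|_0\leq C(s)2^{ci/4}.
\]
Then \eqref{had} gives $\|g_{i+1}-g_i\|_s\leq C(s)2^{-ci/8}$. The constants do not depend on $\theta$. So the maps $\Phi_\theta-\id$, $\theta\in[0,1]^d$, are smooth and bounded in every $C^s$ norm, and $k$ is smooth by \eqref{avg}.

The $\Phi_\theta$, $\theta\in\R^d$, are now smooth diffeomorphisms. They act transitively and satisfy $k\circ\Phi_\theta=k+\theta$, so the rank of $Dk$ is constant. Since $k$ is onto, this rank is $d$ by Sard's theorem. Hence $k$ is a smooth diffeomorphism that conjugates $f$ to $T_\al$. The analytic case follows by Lemma \ref{lan} of the Appendix.
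\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c1}]
Let $f=h\circ T_\al\circ h^{-1}$. The maps $f^n=h\circ T_{n\al}\circ h^{-1}$ are quasiconformal with a dilatation bounded independently of $n$, so $f$ is uniformly quasiconformal. It is homotopic to the identity and has the Diophantine rotation vector $M\al$, where $M\in GL(d,\Z)$ is the linear part of $h$. Let $k$ be the smooth conjugacy to $T_{M\al}$ given by Theorem \ref{t1}. The map $M^{-1}\circ k\circ h$ commutes with $T_\al$, so it is a translation.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
Since $A^{(n)}(x)=B(x+n\al)^{-1}\Lambda^nB(x)$, Proposition \ref{p3} applies. Choose a smooth matrix function $B_0$ such that $Y_0:=B_0B^{-1}$ satisfies $|Y_0-\id|_0\leq1/2$, and let
\[
W_n(x):=\Lambda^{-n}B_0(x+n\al)A^{(n)}(x),\qquad B_N:=\frac1N\sum_{n=0}^{N-1}W_n .
\]
The operator $UY:=\Lambda^{-1}Y(\cdot+\al)\Lambda$ is an isometry for $|\cdot|_0$, and
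\[
Y_N:=B_NB^{-1}=\frac1N\sum_{n=0}^{N-1}U^nY_0 .
\]
So $|Y_N-\id|_0\leq1/2$, and $B_N^{\pm1}$ are uniformly bounded. By Proposition \ref{p3}, $\|W_N\|_s$ and $\|B_N^{\pm1}\|_s$ are $O(N^\eps)$ for all $s$ and $\eps$. Since $W_n(x+\al)A(x)=\Lambda W_{n+1}(x)$, we have
\[
E_N:=B_N(\cdot+\al)AB_N^{-1}-\Lambda=\frac1N\Lambda(W_N-W_0)B_N^{-1}.
\]
This proves (a).

For (b), let $\Pi Y:=\lim\frac1N\sum_{n<N}U^nY$. The limit is uniform for continuous $Y$, by density of trigonometric polynomials. The operator $\Pi$ has norm $1$ and keeps exactly the Fourier coefficients $\hat Y_{ij}(l)$ with $l\cdot\al+\theta_j-\theta_i\in\Z$. There is at most one such $l$ for each $(i,j)$, so $\Pi Y$ is a trigonometric polynomial. If $UZ=Z$, then $\Pi(ZY)=Z\,\Pi Y$. Let $Y_\infty:=\Pi Y_0$. Then $|Y_\infty-\id|_0\leq1/2$, $Y_N\to Y_\infty$ uniformly, and $\Pi Y_N=Y_\infty$ for all $N$.

Put $Z_N:=B_{2N}B_N^{-1}$. It satisfies $Z_N(\cdot+\al)(\Lambda+E_N)=(\Lambda+E_{2N})Z_N$. By (a), $\|UZ_N-Z_N\|_s\leq C(s)N^{-1/2}$ for every $s$. We take $s>\tau+d$ and divide the Fourier coefficients by the nonzero small divisors. This gives
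\[
|Z_N-\Pi Z_N|_0\leq CN^{-1/2}.
\]
Applying $\Pi$ to $Y_{2N}=Z_NY_N$, we get $Y_\infty=(\Pi Z_N)Y_\infty+O(N^{-1/2})$. Hence $|Z_N-\id|_0\leq CN^{-1/2}$, and $|B_{2N}-B_N|_0\leq CN^{-1/2}$. By (a) and \eqref{had}, the sequence $B_{2^i}$ converges in every $C^s$ norm. Its limit $Y_\infty B$ is therefore smooth, and so is $B$.
\end{proof}

\section{Estimates for the iterated cocycle}\label{s3}

In this section we prove Proposition \ref{p3}. Let $M\geq1$ be a bound for all the $|A^{(n)}|_0$, and let $\omega$ be a common modulus of continuity. Fix $s\geq2$ and an integer $K\geq M^2+1$, and put
\[
u(n):=\max_{0\leq n'\leq n}|D^sA^{(n')}|_0 .
\]

\begin{lemma}\label{lco}
There is $t_0>0$ such that, if $0<t\leq t_0$ and $t^su(n)\leq1$, then $t^su(Kn)\leq K^2$.
\end{lemma}

\begin{proof}
Let $n'\leq n$ and $x\in\T^d$. On $\BB(1)$, the function $z\mapsto A^{(n')}(x+tz)-A^{(n')}(x)$ is bounded by $\omega(t)$, and its $s$-th derivative is bounded by $1$. By \eqref{had},
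\begin{equation}\label{mid}
t^j|D^jA^{(n')}|_0\leq C(s)\big(\omega(t)^{1-j/s}+\omega(t)\big),\qquad 1\leq j<s .
\end{equation}
An iterate of order at most $Kn$ is a product of $K$ translates of iterates of order at most $n$. We expand $t^sD^s$ of this product by the Leibniz formula.

There are $K$ terms in which all the derivatives fall on one factor. The products to the left and to the right of that factor are themselves translates of iterates, so each such term is at most $M^2$. The number of the other terms depends only on $K$ and $s$, and each contains a factor of the form \eqref{mid}. Their sum is at most $1$ if $t$ is small, independently of $n$. Finally, $KM^2+1\leq K^2$.
\end{proof}

Decrease $t_0$ so that $t_0^su(1)\leq1$. Applying the lemma successively with $t=t_0K^{-2i/s}$ and $n=K^i$, we get $u(K^i)\leq t_0^{-s}K^{2i}$ for all $i$. Hence $|D^sA^{(n)}|_0\leq C(s)n^2$. By \eqref{had}, $\|A^{(n)}\|_j\leq C(s)n^{2j/s}$ for $j<s$. Since $s$ is arbitrary, Proposition \ref{p3} follows. \qed

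\section{The closure of the iterates}\label{s4}

The goal of this section is to prove Proposition \ref{p1}, together with Lemma \ref{lblow}, which is needed again in Section \ref{s5}.

\subsection{The topological conjugacy}\label{s41}

Since $\mathcal H(M^{-1})=\mathcal H(M)$, all the maps $g=F^n+p$, with $n\in\Z$ and $p\in\Z^d$, satisfy \eqref{qs} with the same $C_0$ and $a$. Taking $z=x+e_1$ in \eqref{qs}, we obtain
\begin{equation}\label{eqc}
C_0^{-1}|x-y|^{1/a}\leq|g(x)-g(y)|\leq C_0|x-y|^a\qquad\text{for }|x-y|\leq1 .
\end{equation}
So the periodic functions $F^n-\id$ have uniformly bounded oscillation. Along the orbit that defines $\al$, the vector $n\al$ is a limit of averages of values of $F^n-\id$. Hence
\begin{equation}\label{dev}
|F^n-\id-n\al|_0\leq C\qquad\text{for all }n\in\Z .
\end{equation}

Let $\cG$ be the closure of $\{F^n+p\}$ for the uniform distance. By \eqref{eqc} and the Arzel\`a--Ascoli theorem, $\cG$ is an abelian group of homeomorphisms of $\R^d$ that contains the integer translations, and $\cG/\Z^d$ is compact. Its elements satisfy \eqref{qs} and \eqref{eqc}.

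By \eqref{dev}, each $g\in\cG$ has a vector $\Theta(g)\in\R^d$ with $|g^n-\id-n\Theta(g)|_0\leq C$ for all $n$. The map $\Theta:\cG\to\R^d$ is a continuous homomorphism and $\Theta(F)=\al$. It is onto, because $\cG/\Z^d$ is compact and $T_\al$ is minimal. Averaging with respect to the Haar probability measure, define
\[
k(x):=\int_{\cG/\Z^d}(g(x)-\Theta(g))\,dg .
\]
Then $k$ is continuous, $k-\id$ is periodic, and $k\circ g=k+\Theta(g)$ for all $g\in\cG$.

\begin{lemma}\label{ltop}
The map $k$ is a homeomorphism.
\end{lemma}

\begin{proof}
The coordinates $\chi_1,\dots,\chi_d$ of $\Theta$ modulo $1$ are characters of $\cG/\Z^d$. They are independent over $\Z$, since $\Theta$ is onto. As $\R^d$ is divisible, the assignment $\chi_j\mapsto e_j$ extends to a homomorphism from the whole character group to $\R^d$. By Pontryagin duality we get a continuous homomorphism $\psi:\R^d\to\cG/\Z^d$ with $\Theta(\psi(\theta))=\theta$ modulo $\Z^d$. Let $\Psi_\theta\in\cG$ be the representative of $\psi(\theta)$ with $\Theta(\Psi_\theta)=\theta$. This defines a continuous action of $\R^d$ on $\R^d$.

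For each $x$, the map $\theta\mapsto\Psi_\theta(x)$ is injective, because $k(\Psi_\theta(x))=k(x)+\theta$. By invariance of domain, it is open. So all the orbits are open, and there is only one orbit. It follows that $\theta\mapsto\Psi_\theta(0)$ is a homeomorphism of $\R^d$, with inverse $k-k(0)$.
\end{proof}

Thus $g=\Phi_{\Theta(g)}$ for every $g\in\cG$, which proves \eqref{avg}. Moreover, $f$ is minimal, and $\cG$ acts freely and transitively on $\R^d$.

\subsection{Small scales}

We apply (Q3) to the cocycle $Df/|\det Df|^{1/d}$ over $f$. It gives a continuous periodic map $P:\R^d\to GL(d,\R)$ such that
\begin{equation}\label{conf}
P(F^n(x))\,DF^n(x)\,P(x)^{-1}\in\R_+\cdot O(d)\qquad\text{for all }n,x .
\end{equation}

\begin{lemma}\label{lblow}
For all $R\geq1$ and $\kappa\in(0,1/2)$ there is $r_0>0$ with the following property. For $g\in\cG$, $x\in\R^d$ and $0<r\leq r_0$, there exist $\lambda>0$ and $O\in O(d)$ such that
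\[
\Big|\frac{1}{\lambda r}P(g(x))\big(g(x+rP(x)^{-1}z)-g(x)\big)-Oz\Big|\leq\kappa\qquad\text{for }|z|\leq R .
\]
\end{lemma}

\begin{proof}
For fixed $r$, \eqref{eqc} confines $\lambda$ to a compact subset of $(0,\infty)$. So by density it is enough to treat $g=F^n$.

Suppose that the statement fails along sequences $n_i$, $x_i$ and $r_i\to0$. Let $y_i=F^{n_i}(x_i)$ and
\[
G_i(z):=\frac1{\lambda_ir_i}P(y_i)\big(F^{n_i}(x_i+r_iP(x_i)^{-1}z)-y_i\big),
\]
where $\lambda_i$ is chosen so that $|G_i(e_1)|=1$. By (Q1), a subsequence of $G_i$ converges locally uniformly to a homeomorphism $G$.

For bounded $z$, the point $x_i+r_iP(x_i)^{-1}z$ is at distance $o(1)$ from $x_i$. By \eqref{eqc}, its image is at distance $o(1)$ from $y_i$. Since $P$ is uniformly continuous, \eqref{conf} gives $\mathcal H(DG_i)\to1$ locally uniformly. By (Q2), $G$ is a similarity. As $G(0)=0$ and $|G(e_1)|=1$, we have $G\in O(d)$, a contradiction.
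\end{proof}

\begin{lemma}\label{ldouble}
There is $\delta>0$ such that $|\Phi_{2\theta}(x)-x|\geq\frac32|\Phi_\theta(x)-x|$ for all $x$ and all $|\theta|\leq\delta$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails along sequences $x_i$ and $\theta_i\to0$. Then $\theta_i\neq0$, and the positive numbers $r_i:=|P(x_i)(\Phi_{\theta_i}(x_i)-x_i)|$ tend to $0$. We read the action of $\cG$ in the chart $z\mapsto x_i+r_iP(x_i)^{-1}z$, and denote by $g_{i,w}$ the element that sends $0$ to $w$ in this chart. Thus $\Phi_{\theta_i}$ becomes $g_{i,u_i}$, with $|u_i|=1$.

Let $w_i$ be any bounded sequence. By Lemma \ref{lblow} and the continuity of $P$,
\[
g_{i,w_i}(z)=w_i+\lambda_i\big(O_iz+\eta_i(z)\big),
\]
where $O_i\in O(d)$ and $\eta_i\to0$ locally uniformly. We claim that $\lambda_i\to1$. If $\lambda_i\leq1-\kappa$ along a subsequence, then $g_{i,w_i}$ sends a fixed large ball into itself for large $i$. If $\lambda_i\geq1+\kappa$, the same is true of
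\[
z\mapsto O_i^{-1}\big(\lambda_i^{-1}(z-w_i)-\eta_i(z)\big).
\]
In both cases Brouwer's theorem gives a fixed point of $g_{i,w_i}$. The action is free, so $g_{i,w_i}=\id$. This forces $\lambda_i\to1$ along the subsequence, a contradiction. The claim is proved.

Passing to a subsequence, $u_i\to u$ and $g_{i,u_i}(z)\to u+Oz$ locally uniformly, with $O\in O(d)$. Fix $w\in\R^d$. Since $\cG$ is abelian,
\[
g_{i,u_i}(w)=g_{i,u_i}(g_{i,w}(0))=g_{i,w}(g_{i,u_i}(0))=g_{i,w}(u_i).
\]
By the claim, $|g_{i,w}(u_i)-w|\to1$. So $|u+(O-\id)w|=1$ for every $w$, and therefore $O=\id$. Hence $g_{i,u_i}^2(0)\to2u$, that is,
\[
\Phi_{2\theta_i}(x_i)-x_i=2(\Phi_{\theta_i}(x_i)-x_i)+o(r_i).
\]
This contradicts the choice of $x_i$ and $\theta_i$.
\end{proof}

If $2^j|\theta|\leq\delta$, Lemma \ref{ldouble} gives $|\Phi_\theta-\id|_0\leq C(2/3)^j$. Since $3/2>\sqrt2$, this implies \eqref{hol}. Proposition \ref{p1} is proved. \qed

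\section{Estimates for the iterated diffeomorphism}\label{s5}

The goal of this section is to prove Proposition \ref{p2}.

\subsection{An invariant gauge}

\begin{definition}
For $x\in\R^d$, let $g_x$ be the element of $\cG$ with $g_x(0)=x$. For $0<t\leq1$ and $n\geq0$, let
\[
\ell(x,t):=|g_x(te_1)-x|,\qquad
G_{n,x,t}(z):=\frac{F^n(x+\ell(x,t)z)-F^n(x)}{\ell(F^n(x),t)} .
\]
\end{definition}

By \eqref{eqc} and \eqref{qs}, for $0<\lambda\leq1$,
\begin{equation}\label{gauge}
C_0^{-1}t^{1/a}\leq\ell(x,t)\leq C_0t^a,\qquad \ell(x,\lambda t)\leq C_0\lambda^a\ell(x,t).
\end{equation}
The rescaled maps compose like the iterates:
\begin{equation}\label{comp}
G_{n+n',x,t}=G_{n',F^n(x),t}\circ G_{n,x,t}.
\end{equation}
Since $F^n\circ g_x=g_{F^n(x)}$, the unit vector $z_{x,t}:=(g_x(te_1)-x)/\ell(x,t)$ satisfies
\begin{equation}\label{unit}
|G_{n,x,t}(z_{x,t})|=1 .
\end{equation}
Together with \eqref{qs}, this gives a bound that is uniform in $n$, $x$ and $t$:
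\begin{equation}\label{apri}
C_0^{-1}|z|^{1/a}\leq|G_{n,x,t}(z)|\leq C_0|z|^a\qquad\text{for }|z|\leq1 .
\end{equation}
Finally, apply Lemma \ref{lblow} with $r=\ell(x,t)$. It shows that $G_{n,x,t}$ is a positive multiple of a map that is close on $\BB(1)$ to $P(F^n(x))^{-1}OP(x)$. By \eqref{unit}, the multiple is bounded. So there are linear maps $L_{n,x,t}$ with
\begin{equation}\label{lin}
\sup_{n,x}\ \sup_{|z|\leq1}|G_{n,x,t}(z)-L_{n,x,t}z|\to0\qquad\text{as }t\to0 .
\end{equation}

\subsection{The inductive step}

Fix $s\geq2$ and put
\[
\cN(n,t):=\max_{0\leq n'\leq n}\ \sup_{x\in\R^d}\ \sup_{|z|\leq1}|D^sG_{n',x,t}(z)| .
\]

\begin{lemma}\label{lstep}
There are an integer $K\geq2$ and $t_0>0$, depending on $f$ and $s$, such that, with $\lambda:=K^{-\frac{2}{a(s-1)}}$,
\[
0<t\leq t_0,\quad\cN(n,t)\leq1\quad\Longrightarrow\quad\cN(Kn,\lambda t)\leq1 .
\]
\end{lemma}

\begin{proof}
We will fix $K$ first and then take $t$ small. The symbol $o(1)$ stands for a quantity that tends to $0$ with $t$, for fixed $K$ and $s$, uniformly in $n$ and $x$.

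Let $n'\leq Kn$ and $G=G_{n',x,t}$. By \eqref{comp}, we can write $G=G_K\circ\dots\circ G_1$, where $G_i=G_{n_i,x_i,t}$ and $0\leq n_i\leq n$. Let $L_i$ be the linear map associated with $G_i$ in \eqref{lin}. On $\BB(1)$ we have $|G_i-L_i|=o(1)$ and $|D^s(G_i-L_i)|\leq1$. By \eqref{had}, on $\BB(1)$,
\begin{equation}\label{flat}
DG_i=L_i+o(1),\qquad D^jG_i=o(1)\quad\text{for }2\leq j<s .
\end{equation}

Let $c_0\in(0,1)$ be given by $C_0c_0^a=1/2$. Each partial composition $G_j\circ\dots\circ G_i$ is again a rescaled iterate, so it satisfies \eqref{apri}. In particular it sends $\BB(c_0)$ into $\BB(1/2)$, and on $\BB(c_0)$ it is within $o(1)$ of $L_j\cdots L_i$. Using \eqref{apri} on the sphere $|z|=c_0$, we get, for $t$ small,
\begin{equation}\label{prod}
\|(L_j\cdots L_i)^{\pm1}\|\leq C_1\qquad\text{for }1\leq i\leq j\leq K .
\end{equation}
Here $C_1\geq1$ depends only on $C_0$ and $a$, and not on $K$.

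We now expand $D^sG$ on $\BB(c_0)$ by the chain rule. There are $K$ terms in which one map $G_i$ is differentiated $s$ times, namely
\[
D(G_K\circ\dots\circ G_{i+1})\cdot D^sG_i\cdot\big(D(G_{i-1}\circ\dots\circ G_1)\big)^{\otimes s}.
\]
By \eqref{flat} and \eqref{prod}, each is at most $C_1^{s+1}+o(1)$. Every other term contains a derivative of some $G_i$ of order between $2$ and $s-1$, and so is $o(1)$. The number of these terms depends only on $K$ and $s$. Moreover $DG=L_K\cdots L_1+o(1)$ on $\BB(c_0)$. Hence, for $t$ small and $|z|\leq c_0$,
\begin{equation}\label{top}
|D^sG(z)|\leq2C_1^{s+1}K,\qquad |G(z)|\geq\frac{|z|}{2C_1}.
\end{equation}

It remains to change the scale. We have $G_{n',x,\lambda t}(z)=\nu^{-1}G(\mu z)$, where
\[
\mu=\frac{\ell(x,\lambda t)}{\ell(x,t)},\qquad\nu=\frac{\ell(F^{n'}(x),\lambda t)}{\ell(F^{n'}(x),t)} .
\]
By \eqref{gauge}, $\mu\leq C_0K^{-2/(s-1)}$, which is at most $c_0$ if $K$ is large. By \eqref{unit} and \eqref{top}, $\nu=|G(\mu z_{x,\lambda t})|\geq\mu/(2C_1)$. So on $\BB(1)$,
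\[
|D^sG_{n',x,\lambda t}|\leq2C_1\mu^{s-1}\cdot2C_1^{s+1}K\leq\frac{4C_1^{s+2}C_0^{s-1}}{K}.
\]
We choose $K$ so that this is at most $1$ and $C_0K^{-2/(s-1)}\leq c_0$. We then choose $t_0$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p2}]
Since $F^{-1}$ is Lipschitz, $\ell(x,t)\leq C\ell(F(x),t)$. So $\cN(1,t)\leq C\sup_x\ell(x,t)^{s-1}$, and we may decrease $t_0$ so that $\cN(1,t_0)\leq1$. By Lemma \ref{lstep}, $\cN(K^i,\lambda^it_0)\leq1$ for all $i$.

Given $n\geq1$, let $i$ be the least integer with $K^i\geq n$, and let $t=\lambda^it_0$. By \eqref{apri} and \eqref{had}, $|D^jG_{n,x,t}(0)|\leq C(s)$ for $1\leq j\leq s$. Then, by \eqref{gauge},
\[
|D^jF^n(x)|=\frac{\ell(F^n(x),t)}{\ell(x,t)^j}\,|D^jG_{n,x,t}(0)|\leq C(s)t^{-j/a}\leq C(s)\,n^{\frac{2j}{a^2(s-1)}} .
\]
The number $a$ does not depend on $s$, and $s$ is arbitrary.
\end{proof}

\begin{remark}\label{r1}
Let $f_1,\dots,f_r$ be commuting, uniformly quasiconformal $C^\infty$ diffeomorphisms of $\T^d$, $d\geq 2$, homotopic to the identity. Suppose that their rotation vectors satisfy $\max_i\dz{l\cdot\al_i}\geq\gamma|l|^{-\tau}$ for $l\neq0$. Then they are simultaneously $C^\infty$-conjugated to translations.

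Indeed, the lifts commute, since conjugation by one of them preserves the rotation vector of the others. The maps $F^n=F_1^{n_1}\circ\dots\circ F_r^{n_r}$, $n\in\Z^r$, have uniformly bounded dilatation. Sections \ref{s4} and \ref{s5} then apply without change, with $n\al=\sum n_i\al_i$ and with $\sum|n_i|$ as the size of $n$. In Lemma \ref{ldense} one averages over $n\in\{0,\dots,N-1\}^r$.
\end{remark}

\section{Proof of Theorem \ref{t3} and of Corollary \ref{c3}}\label{s6}

A continuous conjugacy to a constant rotation gives $y_n=n\rho'+O(1)$ for some $\rho'$, and then $\rho'=\rho$. This is the easy direction of Theorem \ref{t3}.

Conversely, suppose that $y_n-n\rho$ is bounded along one forward orbit. Then $y_n-y-n\rho$ is bounded, uniformly in $n\geq 0$, for all starting points $(x,y)$ on that orbit. The map $S$ is increasing in $y$ and commutes with $y\mapsto y+1/2$, and $T_\al$ is minimal. So the bound extends to all $(x,y)$, and then to all $n\in\Z$. Define
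\[
\varphi(x,y):=\sup_{n\in\Z}(y_n-n\rho).
\]
This function is lower semicontinuous and nondecreasing in $y$, and $\varphi-y$ is bounded. It satisfies $\varphi(x,y+1/2)=\varphi(x,y)+1/2$ and $\varphi\circ S=\varphi+\rho$. For $d=1$, the next lemma is a form of the semi-conjugacy theorem of J\"ager and Stark \cite{JS}.

\begin{lemma}\label{lsemi}
The function $\varphi$ is continuous.
\end{lemma}

\begin{proof}
Let $I(x,y)$ be the closed interval between the lower and upper limits of $\varphi$ at $(x,y)$. For $\kappa>0$, let $X_\kappa$ be the set of $(x,c)\in\T^d\times\R$ such that $[c,c+\kappa]\subset I(x,y)$ for some $y$. This set is closed, and it is invariant under the translations by $(\al,\rho)$ and by $(0,1/2)$. By minimality, it is either empty or everything.

By Baire's theorem, there is a point $x$ at which all the lower semicontinuous functions $\varphi(\cdot,y)$, $y$ rational, are continuous. At this point, monotonicity gives $I(x,y)=[\varphi(x,y^-),\varphi(x,y^+)]$ for every $y$. These intervals are bounded and have disjoint interiors. If $X_\kappa$ were everything, the overlapping intervals $[j\kappa/2,j\kappa/2+\kappa]$, $j\geq0$, would all lie in the same one of them, which is impossible. So $X_\kappa$ is empty for every $\kappa$.
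\end{proof}

The Stieltjes measures $\mu_x:=2\,d_y\varphi(x,\cdot)$ are therefore probability measures without atoms on the projective line $\R/\frac12\Z$. They depend continuously on $x$ for the weak topology, and $A(x)_*\mu_x=\mu_{x+\al}$. The conformal barycenter of Douady and Earle \cite{DE} assigns to each probability measure without atoms a point of the upper half-plane, continuously and $SL(2,\R)$-equivariantly. So we get a continuous function $m$ with values in the upper half-plane such that $A(x)\cdot m(x)=m(x+\al)$.

Let $B_1(x)\in SL(2,\R)$ be the upper triangular matrix with positive diagonal that sends $m(x)$ to $i$. Then $B_1$ is continuous and homotopic to a constant. Hence
\[
B_1(x+\al)A(x)B_1(x)^{-1}=R_{\phi(x)},
\]
where $\phi:\T^d\to\R$ is continuous and the Birkhoff sums of $\phi-\rho$ are bounded. By the Gottschalk--Hedlund theorem, $\phi-\rho=b(\cdot+\al)-b$ with $b$ continuous. So $B:=R_{-b}B_1$ is a continuous conjugacy to $R_\rho$. After diagonalizing $R_\rho$ over $\C$, Theorem \ref{t2}(b) applies with $\theta_1=-\theta_2=\rho$ and shows that $B$ is smooth. This proves Theorem \ref{t3}. \qed

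\begin{proof}[\bf Proof of Corollary \ref{c3}]
Assume $w\neq0$, and let $u(x)=\sum w_ne^{2\pi in\cdot x}$. The continuous column vector $V(x)=(u(x),e^{-2\pi i\theta}u(x-\al))$ satisfies
\[
A_{v,E}(x)V(x)=e^{2\pi i\theta}V(x+\al).
\]
By minimality, $V$ vanishes nowhere and $\det(V,\overline V)$ is constant. If this constant were $0$, we would have $\overline V=\zeta V$ with $\zeta$ continuous, $|\zeta|=1$ and $\zeta(x+\al)=e^{4\pi i\theta}\zeta(x)$. This would give $2\theta\in\Z^d\cdot\al+\Z$, which is excluded. So $(V,\overline V)^{-1}$ is a continuous conjugacy to $\mathrm{diag}(e^{2\pi i\theta},e^{-2\pi i\theta})$. By Theorem \ref{t2}(b), $u$ is smooth.
\end{proof}

\section{Appendix}

\begin{lemma}\label{ldense}
If $\al$ is Diophantine with exponent $\tau$, the points $n\al$, $0\leq n<N$, are $CN^{-1/(\tau+d)}$-dense in $\T^d$.
\end{lemma}

\begin{proof}
Suppose that they miss a ball of radius $\delta$. Take $\chi\geq0$ supported in this ball, with $\hat\chi(0)=1$ and $|\hat\chi(l)|\leq C(s)(1+\delta|l|)^{-s}$ for all $s$. The average of $\chi(n\al)$ over $0\leq n<N$ is zero. Expanding in Fourier series, we get
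\[
1\leq\sum_{l\neq0}\frac{|\hat\chi(l)|}{2N\dz{l\cdot\al}}\leq\frac{C}{N\delta^{\tau+d}} .\qedhere
\]
\end{proof}

\begin{lemma}\label{lan}
Let $\al$ be Diophantine and let $F$ be the lift of an analytic diffeomorphism of $\T^d$. Suppose that $F\circ h=h\circ T_\al$, where $h$ is a $C^\infty$ diffeomorphism with $h-\id$ periodic. Then $h$ is analytic.
\end{lemma}

\begin{proof}
We use the local theorem of Arnold and Moser \cite{Ar,Mo} in the following form. There are $c,\sigma>0$, depending on $\al$, with this property. Let $0<r\leq1$, and let $g-T_\al$ be periodic, real on $\R^d$, holomorphic and bounded by $cr^\sigma$ on $|\mathrm{Im}\,z|<r$. Then $g=\psi\circ T_\al\circ\psi^{-1}+\beta$, where $\beta\in\R^d$, $\psi-\id$ is periodic and analytic, and $|D\psi-\id|_0\leq1/4$.

In this situation the scalar product of $\psi^{-1}\circ g\circ\psi-T_\al$ with $\beta$ is everywhere at least $|\beta|^2/2$. So $\beta=0$ if $g$ has rotation vector $\al$.

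Let $h_N-\id$ be the Fourier truncation of $h-\id$ at order $N$. On $|\mathrm{Im}\,z|\leq1/N$, the derivatives of $h_N$ of each order are bounded uniformly in $N$, and so is $(Dh_N)^{-1}$ for large $N$. The function $F\circ h_N-h_N\circ T_\al$ and all its derivatives are $O(N^{-s})$ on $\R^d$, for every $s$. By Taylor's formula, this function is $O(N^{-s})$ on the strip as well. By the inverse function theorem, $g=h_N^{-1}\circ F\circ h_N$ is holomorphic and within $O(N^{-s})$ of $T_\al$ on $|\mathrm{Im}\,z|<1/(2N)$.

For $s>\sigma$ and $N$ large, the local theorem applies to $g$. So $h_N\circ\psi$ is an analytic conjugacy between $T_\al$ and $F$. It differs from $h$ by composition with a translation.
\end{proof}

\end{document}
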